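\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\CE}{\mathsf E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Fourier's law for the billiard lattice]{Fourier's law for the billiard lattice with weak scattering, without the rare interaction limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
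We consider the Gaspard--Gilbert chain of hard balls, each confined to its own cell and colliding elastically with its neighbours. The usual approach to its heat conduction first makes the collisions infinitely rare, which gives a stochastic energy exchange model, and then relies on a spectral gap estimate. We keep the geometry fixed and use no spectral gap. The only randomness in the bulk is an arbitrarily weak scattering, which changes the direction of a ball but not its energy. For cells of dimension at least three, we prove Fourier's law in linear response. The steady heat flux through $N$ cells is asymptotic to $\kappa/N$ per unit temperature difference, where $0<\kappa<\infty$ is given by a variational Green--Kubo formula, and the temperature profile is asymptotically linear. We also prove that, on the diffusive scale, energy fluctuations relax according to the heat equation with the same conductivity.
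\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and model}

Deriving Fourier's law from mechanics is a basic open problem \cite{BLR}. Gaspard and Gilbert \cite{GG08,GG09} proposed to attack it for a lattice of hard balls trapped in cells, a system that goes back to \cite{BLPS}. Neighbouring balls can collide, so energy is transported while mass is not. Their plan has two steps. One first lets the collision frequency tend to zero, to obtain a Markov process of energy exchanges. One then derives the heat equation from this process.

The second step calls for Varadhan's nongradient method \cite{V}, whose main input is a spectral gap of order $N^{-2}$. Grigo, Khanin and Sz\'asz \cite{GKS} proved such a bound for uniformly positive rates. Sasada \cite{S} treated the rates of the billiard lattice, which vanish at zero energy. Carlen, Posta and T\'oth \cite{CPT} report an error in a three-site computation used there, and prove the mean-field gap by another method.

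In this plan the interaction is switched off before the system becomes large. Even when completed, it would not describe a long chain with a given geometry, which is the object of physical interest. Here we study such a chain directly. We add a weak noise that carries no energy from one ball to another, and we work to first order in the temperature differences.

\emph{The billiard.} Let $d\ge3$, and let $\e$ be the first unit vector of $\R^d$. Let $Q\subset\{|q|<r\}$ be an open set with piecewise smooth boundary, star-shaped with respect to every point of a neighbourhood of the origin. Ball $x$ has unit mass, diameter $\sigma$, centre $x\e+q_x$ with $q_x\in Q$, and velocity $v_x$. We write
\[
s_x=|v_x|,\qquad E_x=s_x^2/2,\qquad \bar E_x=E_x-d/2 .
\]
The centres are reflected specularly at $\partial Q$, and the balls collide elastically. We assume
\begin{equation}\label{geom}
\operatorname{dist}(Q,Q+\e)<\sigma,\qquad \sigma^2<1-2r .
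\end{equation}
The first condition says that neighbours can collide. The second implies that only neighbours can, and that $\alpha:=1-r-\sigma$ is positive. Ball $x$ can touch ball $x\pm1$ only if $\pm q_x^1>\alpha$, where $q^1$ is the first coordinate. For example, $Q$ may be a ball, or the dispersing cell enclosed by overlapping spheres centred at the vertices of the unit cube.

\emph{The scattering.} At rate $\gamma(s_x)$, the direction of $v_x$ is replaced by a uniformly distributed one. The position and the speed do not change. We assume that, for some constants $\gamma_0>0$, $C$ and $k$,
\begin{equation}\label{rate}
\gamma_0(1+s^2)\le\gamma(s)\le C(1+s)^k .
\end{equation}
One can take $\gamma(s)=\gamma_0(1+s^2)$ with $\gamma_0$ as small as one likes. If $\Pi_x$ denotes the average over the direction of $v_x$, the generator of the scattering is
\[
S=\sum_x\gamma(s_x)(\Pi_x-1).
\]

\emph{Equilibrium.} We choose units in which the temperature is $1$. Under the equilibrium measure $\mu$ of the infinite chain, the velocities are independent standard Gaussians, with law $\mathsf M$, and are independent of the positions. Let $\mathsf t(q,q')$ be the indicator of $|\e+q'-q|>\sigma$. Let $a_+$ and $a_-$ be the positive right and left eigenfunctions of this kernel on $Q$, normalized by $a_\pm(q)=1$ for $\pm q^1\le\alpha$. Then $0<a_\pm\le1$, and the density of $(q_i,\dots,q_j)$ is proportional to
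\[
a_-(q_i)\,\mathsf t(q_i,q_{i+1})\cdots\mathsf t(q_{j-1},q_j)\,a_+(q_j).
\]
We have $\mathsf t(q,q')=1$ whenever $q^1\le\alpha$ or $q'^1\ge-\alpha$. So the positions form a Markov chain that satisfies Doeblin's condition and mixes exponentially fast.

\emph{The open chain.} It consists of the balls $0,\dots,N$. We close it by two flat walls, replacing the end cells by $Q_0=Q\cap\{q^1>-b_-\}$ and $Q_N=Q\cap\{q^1<b_+\}$. The numbers $b_\pm>\alpha$ are fixed by
\begin{equation}\label{ends}
|Q_0|=\int_Qa_-\,dq,\qquad |Q_N|=\int_Qa_+\,dq .
\end{equation}
Thus each end cell loses the volume that the missing neighbour would exclude on average. Let $\mu_N$ be the measure with uniform non-overlapping positions and standard Gaussian velocities. By \eqref{ends}, the balls $1,\dots,N-1$ have the same law under $\mu_N$ and under $\mu$.

While ball $0$ is in $U_L=Q_0\cap\{q^1<0\}$, the left reservoir replaces it at rate one by a ball with a uniform position in $U_L$ and a Maxwellian velocity at temperature $T_L$. The right reservoir acts in the same way on ball $N$, in $U_R=Q_N\cap\{q^1>0\}$ and at temperature $T_R$. The billiard flow is defined almost everywhere and preserves $\mu_N$ \cite[Chapter 6]{CFS}. For $T_L=T_R=1$ the process is stationary under $\mu_N$. Its semigroup $P_t$ has generator
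\[
L=A+S+B_L+B_R ,
\]
where $A$ generates the billiard flow and $B_L,B_R$ describe the reservoirs. The operators $-B_L$ and $-B_R$ are orthogonal projections in $L^2(\mu_N)$.

\subsection{Notation and main results}

Take $T_L=1+\varepsilon$ and $T_R=1$, and start from $\mu_N$. Let $\mathcal J^\varepsilon_N(t)$ be the expected rate at which energy enters the right reservoir at time $t$. Let $\mathcal T_N^\varepsilon(x,t)$ be the expectation of $\frac2dE_x$ at time $t$. As usual in linear response theory, we first differentiate in $\varepsilon$ and then let time tend to infinity:
\[
\mathcal J_N=\lim_{\lambda\downarrow0}\lambda\int_0^\infty e^{-\lambda t}\,\partial_\varepsilon\mathcal J_N^\varepsilon(t)\big|_{\varepsilon=0}\,dt,
\qquad
\mathcal T_N(x)=\lim_{\lambda\downarrow0}\lambda\int_0^\infty e^{-\lambda t}\,\partial_\varepsilon\mathcal T_N^\varepsilon(x,t)\big|_{\varepsilon=0}\,dt .
\]

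To define the conductivity we need some notation. Let $R$ reverse all velocities. We call $f$ \emph{even} if $Rf=f$ and \emph{odd} if $Rf=-f$, and we put $f^\pm=(f\pm Rf)/2$. A function $g$ of finitely many balls is \emph{admissible} if
\begin{itemize}
\item $g$ and the distributional derivative $Ag=\sum_xv_x\cdot\nabla_{q_x}g$ belong to $L^p$ for all $p<\infty$;
\item $g$ is continuous across almost every collision, with a wall or with a neighbour.
\end{itemize}
Let $\tau_x$ be the lattice shift. For local functions put $\lla f,f'\rra=\sum_x\operatorname{Cov}_\mu(f,\tau_xf')$.

Let $\psi(q)$ equal $q^1/(2\alpha)$ for $|q^1|\le\alpha$, and $\pm\frac12$ for $\pm q^1\ge\alpha$. Two colliding balls have the same value of $x+\psi(q_x)$. Hence $j=E_0\,v_0\cdot\nabla\psi(q_0)$ is the energy current through cell $0$. Define
\begin{equation}\label{kappa}
\kappa=\inf_g\Q(g),\qquad
\Q(g)=\lla g,-Sg\rra+\lla j+Ag,(-S)^{-1}(j+Ag)\rra ,
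\end{equation}
where $g$ ranges over the even admissible local functions of the infinite chain.

\begin{theorem}[Fourier's law]\label{thm1}
Assume \eqref{geom} and \eqref{rate}. The limits $\mathcal J_N$ and $\mathcal T_N(x)$ exist, $0<\kappa<\infty$, and
\[
\lim_{N\to\infty}N\mathcal J_N=\kappa,\qquad
\lim_{N\to\infty}\ \max_{0\le x\le N}\Big|\mathcal T_N(x)-\Big(1-\frac xN\Big)\Big|=0 .
\]
\end{theorem}

The same constant governs the time-dependent problem. For $\varphi\in C[0,1]$ put
\[
Y_N(\varphi)=N^{-1/2}\sum_{x=0}^N\varphi(x/N)\bar E_x .
\]

\begin{theorem}[Heat equation]\label{thm2}
Let $\varphi\in C[0,1]$ vanish at $0$ and $1$. Let $\varphi_t$ solve $\frac d2\partial_t\varphi_t=\kappa\varphi_t''$ with $\varphi_0=\varphi$ and zero boundary values. Then, locally uniformly in $t\ge0$,
\[
\lim_{N\to\infty}\big\|P_{N^2t}Y_N(\varphi)-Y_N(\varphi_t)\big\|_{L^2(\mu_N)}=0 .
\]
\end{theorem}

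In particular, the rescaled space-time covariance of the energy converges to the Dirichlet heat kernel times $d/2$. Also, the expected energy field follows the heat equation from any initial laws whose densities are bounded in $L^2(\mu_N)$. This includes local equilibria with temperature variations of order $N^{-1/2}$.

\begin{remark}
The proof shows that $N\mathcal J_N$ is the Green--Kubo integral of the total current of the open chain, and that $N\mathcal J_N\ge\kappa-CN^{-1/2}$.
\end{remark}

\begin{remark}
A ball of speed $s$ near the centre of its cell needs a time at least of order $1/s$ to meet a neighbour. Therefore $L$ has no spectral gap, even for fixed $N$, and the route of \cite{GKS,S} is not available for the billiard itself.
\end{remark}

\begin{remark}
We do not treat the billiard without noise, finite temperature differences, or the nonlinear hydrodynamic limit. The growth condition in \eqref{rate}, the resampling of positions by the reservoirs, and the choice \eqref{ends} are technical assumptions used in Section~\ref{sec3}. The hypothesis $d\ge3$ enters only in Proposition~\ref{prop:bond}. For discs, our proof still gives $N\mathcal J_N\to\kappa<\infty$, but not $\kappa>0$.
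\end{remark}

We know of no earlier theorem on the conductivity of the billiard lattice at fixed interaction strength, with or without noise. The closest work concerns smooth chains. For anharmonic chains with random velocity flips, Bernardin and Olla \cite{BO} proved that the Green--Kubo formula converges and gave bounds for it. They left Fourier's law open except in the harmonic case. Olla and Sasada \cite{OS} obtained the heat equation for equilibrium fluctuations of an anharmonic chain. Their noise moves energy between sites, and their proof needs a spectral gap and a sector condition; see the discussion in \cite{O}. For harmonic chains much more is known, see \cite{CLO,KOS} and the references there. The weak coupling analogue of the first step of Gaspard and Gilbert was carried out in \cite{DL,LO}, and \cite{BHLLO} studies a formal expansion of the conductivity in the coupling.

Our starting point is a Dirichlet principle, obtained by eliminating the odd part of the resolvent equation. This device is known in homogenization \cite{CG} and for non-reversible Markov processes \cite{GL}. The splitting into even and odd parts is also the basis of \cite{BO}. Comparing finite-volume Dirichlet problems with a formula such as \eqref{kappa} is classical too, and was done for reversible particle systems in \cite{FGW,GGM}.

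The new ingredient is a way to cut a function of the billiard in two without creating jumps at collisions. The cut slides through a ball while that ball crosses the middle of its cell. The error it produces is a martingale difference, so it almost disappears on averaging over translations. Positivity of $\kappa$ comes from a test function built on the conservation of momentum in one collision.

The paper is organized as follows. In Section~\ref{sec2} we deduce Theorem~\ref{thm1} from two propositions. The first, proved in Section~\ref{sec3}, embeds the open chain in the infinite one. The second, proved in Section~\ref{sec4}, estimates the energy transfer between neighbours. Section~\ref{sec5} proves Theorem~\ref{thm2}, using a description of the conserved quantities given in the Appendix.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu_N)$ or $L^2(\mu)$. Constants $C$ do not depend on $N$ or $\lambda$. Put
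\[
\Pi=\prod_x\Pi_x,\qquad \|f\|_{\pm1}^2=\la f,(-S)^{\pm1}f\ra .
\]
We have $-S\ge\gamma_0(1-\Pi)$, and $\Pi f=0$ for odd $f$. Thus $\|f\|_{-1}^2\le\gamma_0^{-1}\|f\|^2$ for odd $f$. An operator that commutes with the semigroup of $S$ has the same bound for $\|\cdot\|_{\pm1}$ as for $\|\cdot\|$. We use this fact repeatedly.

In a finite chain, an admissible function is absolutely continuous along almost every orbit. So $A$ is antisymmetric on admissible functions. By \eqref{ends}, any identity between local functions of the infinite chain can be checked in a long finite chain.

In the infinite chain, let $\CE_x$ be the conditional expectation given the balls $y\le x$, and let $\Delta_x=\CE_x-\CE_{x-1}$. Let $\mathbb M$ be the range of $\Delta_0$ in $L^2(\mu)$. Following Gordin \cite{Go}, we associate with a local function $f$ the martingale difference
\[
[f]=\sum_x\tau_{-x}\Delta_xf\in\mathbb M .
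\]
The series converges by exponential mixing, and $\lla f,f'\rra=\la[f],[f']\ra$. Therefore
\[
\Q(g)=\|[g]\|_1^2+\|[j+Ag]\|_{-1}^2 .
\]
If $f$ depends on the balls $0,\dots,N$ and $\Pi f=0$, only $N+1$ terms of the series are nonzero. The Schwarz inequality then gives
\begin{equation}\label{avg}
\|[f]\|^2\le(N+1)\|f\|^2 .
\end{equation}

On the open chain put $K=-(S+B_L+B_R)$ and $\D(f)=\la f,Kf\ra$. For $\lambda\ge0$, odd $h$ and even admissible $G$, define
\[
|h|_\lambda^2=\la h,(\lambda+K)^{-1}h\ra,\qquad
\E_\lambda(G)=\lambda\|G\|^2+\D(G)+|AG|_\lambda^2 .
\]
Since $K\ge-S\ge\gamma_0$ on odd functions,
\begin{equation}\label{norms}
|h|_\lambda^2\le|h|_0^2\le(1+\lambda/\gamma_0)|h|_\lambda^2,\qquad |h|_0\le\|h\|_{-1}.
\end{equation}

\begin{lemma}[Dirichlet principle]\label{lem:dir}
Let $\lambda>0$, let $f\in L^p(\mu_N)$ for all $p<\infty$, and let $z=(\lambda-L)^{-1}f$. Then $z$ is admissible,
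\begin{equation}\label{odd}
f^-+Az^+=(\lambda+K)z^-,\qquad \lambda\|z\|^2+\D(z)=\la f,z\ra ,
\end{equation}
and for every even admissible $G$,
\begin{equation}\label{dir}
\lambda\|G\|^2+\D(G)+|f^-+AG|_\lambda^2-2\la f^+,G\ra=\la f^--f^+,z\ra+\E_\lambda(G-z^+).
\end{equation}
\end{lemma}

\begin{proof}
Since $P_t$ contracts every $L^p$, the function $z$ lies in every $L^p$. By \eqref{rate}, so does $Kz$. The operators $B_L,B_R$ are bounded. The operator $S$ is bounded on each set $\{\sum E_x\le\text{const}\}$, and these sets are invariant under $A+S$. Hence $Az=(\lambda+K)z-f$ along the flow, and $z$ is admissible.

The operator $A$ exchanges even and odd functions, while $K$ preserves them. This gives \eqref{odd}, and also $(\lambda+K)z^+=f^++Az^-$. Pairing the last equation with $G$ and using \eqref{odd},
\[
\la G,(\lambda+K)z^+\ra+\la AG,(\lambda+K)^{-1}(f^-+Az^+)\ra=\la f^+,G\ra .
\]
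So $z^+$ is a critical point of the left side of \eqref{dir}, whose quadratic part is $\E_\lambda$. The value at $z^+$ is $\lambda\|z\|^2+\D(z)-2\la f^+,z\ra=\la f^--f^+,z\ra$.
\end{proof}

We next introduce test functions. Put $\psi_x=\psi(q_x)$ for $0<x<N$, and put $\psi_0=\max(\psi(q_0),0)$ and $\psi_N=\min(\psi(q_N),0)$. Let
\[
j_x=E_x\,v_x\cdot\nabla\psi_x,\qquad J=\sum_{x=0}^Nj_x .
\]
Note that $[J]=N[j]$, because the two end currents are translates of the two halves of $j$. For $\theta\in C^2[0,1]$ and an even admissible local function $g$, define
\[
W(\theta)=\sum_{x=0}^N\theta\Big(\frac{x+\psi_x}N\Big)E_x,\qquad
G(\theta,g)=W(\theta)+\frac1N{\sum_x}'\theta'(x/N)\,\tau_xg .
\]
The primed sum runs over those $x$ for which $\tau_xg$ involves neither end ball. Both functions are even and admissible.

\begin{lemma}\label{lem:test}
The function $G=G(\theta,g)$ satisfies $B_LG=\theta(0)B_LE_0$ and $B_RG=\theta(1)B_RE_N$. Moreover,
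\[
\lim_{N\to\infty}N\big(\|G\|_1^2+\|AG\|_{-1}^2\big)=\Q(g)\int_0^1\theta'^2 .
\]
\end{lemma}

\begin{proof}
The first claim holds because $\psi_0=0$ on $U_L$ and $\psi_N=0$ on $U_R$. We have $SW(\theta)=0$ and
\[
AW(\theta)=\frac1N\sum_x\theta'\Big(\frac{x+\psi_x}N\Big)j_x .
\]
Up to errors bounded in $L^2$, the functions $N(-S)^{1/2}G$ and $N(-S)^{-1/2}AG$ are therefore sums of translates of $(-S)^{1/2}g$ and $(-S)^{-1/2}(j+Ag)$, with weights $\theta'(x/N)$. These two local functions are annihilated by $\Pi$, so their translates with disjoint supports are orthogonal. Expanding the squares gives the limit.
\end{proof}

The next two propositions contain the main work.

\begin{proposition}\label{prop:glue}
There is a linear map $f\mapsto\hat f$, from functions of the open chain to functions of the balls $0,\dots,N$ of the infinite chain, with the following properties.
\begin{itemize}
\item[(i)] It is a contraction in $L^2$ and commutes with $R$ and $S$. It preserves admissibility, and it preserves the conditional expectation given the balls $1,\dots,N-1$. Also $\hat J=J$.
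\item[(ii)] For $f$ and $z$ as in Lemma~\ref{lem:dir},
\[
\hat f^-+A\hat z^+=(\lambda-S)\hat z^-+e_L+e_R .
\]
Here $e_L$ and $e_R$ are odd functions of the balls $0,\dots,N$, with
\[
\|e_L\|_{-1}^2+\|e_R\|_{-1}^2\le C\D(z).
\]
The conditional mean of $e_L$ given the balls $x>0$ vanishes, and so does that of $e_R$ given the balls $x<N$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:bond}
For every even admissible function $G$ of the open chain and all $0\le x\le y\le N$,
\begin{align}
\la E_x-E_y,G\ra^2&\le C(y-x)\big(\|G\|_1^2+|AG|_0^2\big),\label{bond1}\\
\la\bar E_x,G\ra^2&\le CN\E_0(G).\label{bond2}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1: the response.} Changing $T_L$ perturbs the forward generator by a bounded operator on $L^2(\mu_N)$, which depends smoothly on $\varepsilon$. So the density at time $t$ is $1+\varepsilon u(t)+O(\varepsilon^2)$ in $L^2$, where
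\[
\partial_tu=L^*u-B_LE_0,\qquad u(0)=0,\qquad L^*=RLR .
\]
The Abel mean of $u$ is $u_\lambda=-(\lambda-L^*)^{-1}B_LE_0$. From $\lambda\|u_\lambda\|^2+\D(u_\lambda)=-\la B_LE_0,u_\lambda\ra$ we get $\lambda\|u_\lambda\|^2\le C$. We must find the limits of $-\la B_RE_N,u_\lambda\ra$ and $\frac2d\la\bar E_x,u_\lambda\ra$.

Let $W_1=W(\theta)$ with $\theta(\xi)=\xi$. Then $LW_1=J/N+B_RE_N$ and $B_LW_1=0$. Hence
\[
-\la B_RE_N,u_\lambda\ra=\tfrac1N\la J,u_\lambda\ra-\lambda\la W_1,u_\lambda\ra ,
\]
and the last term tends to zero with $\lambda$.

Let $W_0$ be $W(\theta)$ minus its mean, with $\theta(\xi)=1-\xi$. Then $L^*W_0=J/N+B_LE_0$, so that
\[
u_\lambda=W_0-\tfrac1NRz_\lambda-Rw_\lambda,\qquad z_\lambda=(\lambda-L)^{-1}J,\quad w_\lambda=\lambda(\lambda-L)^{-1}W_0 .
\]
By \eqref{odd}, and by \eqref{dir} with $G=0$, both $\D(w_\lambda)$ and $\E_\lambda(w_\lambda^+)$ are at most $\lambda\|W_0\|^2$. Therefore $\la J,w_\lambda\ra\to0$. By \eqref{norms} and \eqref{bond2}, also $\la\bar E_x,w_\lambda\ra\to0$. Thus, provided the limits exist,
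\begin{equation}\label{resp}
N\mathcal J_N=\frac1N\lim_{\lambda\downarrow0}\la J,z_\lambda\ra,\qquad
\mathcal T_N(x)=1-\frac{x+\la\psi_x,1\ra}N-\frac2{dN}\lim_{\lambda\downarrow0}\la\bar E_x,z_\lambda^+\ra .
\end{equation}

By \eqref{dir}, $\la J,z_\lambda\ra$ is the minimum over $G$ of $\lambda\|G\|^2+\D(G)+|J+AG|_\lambda^2$, attained at $z_\lambda^+$. By \eqref{norms}, it converges to
\[
N\kappa_N:=\inf_G\big\{\D(G)+|J+AG|_0^2\big\},
\]
and $z_\lambda^+$ is a minimizing family for this problem. The parallelogram identity shows that it is Cauchy for $\E_0$. With \eqref{bond2}, both limits in \eqref{resp} exist, and $N\mathcal J_N=\kappa_N$.

\emph{Step 2: the flux.} Let $G_g=\sum_x'\tau_xg$. For $\theta(\xi)=1-\xi$ we have $J+AG_g=-NAG(\theta,g)$. So Lemma~\ref{lem:test} and \eqref{norms} give
\begin{equation}\label{upper}
\D(G_g)+|J+AG_g|_0^2\le N\Q(g)+o(N).
\end{equation}
Hence $\limsup\kappa_N\le\kappa\le\Q(0)<\infty$.

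For the converse, take $g=\hat z_\lambda^+/N$ in \eqref{kappa}. By Proposition~\ref{prop:glue},
\[
N[j+Ag]=[(\lambda-S)\hat z_\lambda^-]+[e_L]+[e_R].
\]
The translates of $(-S)^{-1/2}e_R$ are martingale differences, so $\|[e_R]\|_{-1}=\|e_R\|_{-1}$. The same holds for $e_L$, with the order of the sites reversed. To the other terms we apply \eqref{avg}. Since $\|z^+\|_1^2+\|z^-\|_1^2\le\D(z)$, we obtain
\[
N\kappa^{1/2}\le N\Q(g)^{1/2}\le\Big(\sqrt{N+1}\,\big(1+\lambda/\gamma_0\big)+C\Big)\D(z_\lambda)^{1/2}.
\]
Now $\D(z_\lambda)\le\la J,z_\lambda\ra\to N\kappa_N$ as $\lambda\downarrow0$. Thus $\kappa\le(1+CN^{-1/2})\kappa_N$, and $\kappa_N\to\kappa$.

\emph{Step 3: positivity.} Apply \eqref{bond1} with $x=0$, $y=N$ and $G=NG(\theta,g)$, where $\theta(\xi)=1-\xi$. The left side is $(dN/2+O(1))^2$. By Lemma~\ref{lem:test}, the right side is at most $CN^2(\Q(g)+o(1))$. So $\Q(g)\ge d^2/(4C)$ for every $g$, and $\kappa>0$.

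\emph{Step 4: the profile.} By \eqref{dir}, \eqref{norms} and \eqref{upper},
\[
\limsup_{\lambda\downarrow0}\E_0(G_g-z_\lambda^+)\le N(\Q(g)-\kappa_N)+o(N).
\]
The velocity $v_x$ is independent of all other variables, so $\la\bar E_x,G_g\ra$ is bounded uniformly in $x$ and $N$. Hence \eqref{bond2} gives
\[
\limsup_{N\to\infty}\ \max_x\frac1N\Big|\lim_{\lambda\downarrow0}\la\bar E_x,z_\lambda^+\ra\Big|\le C(\Q(g)-\kappa)^{1/2}.
\]
We let $\Q(g)\downarrow\kappa$ and use \eqref{resp}.
\end{proof}

\section{Reduction to the infinite chain}\label{sec3}

The conditional expectation $\CE_xf$ of an admissible function is in general not admissible, because it jumps when ball $x$ hits ball $x+1$. We therefore keep ball $x$ when it is on the left of its cell, and average it out when it is on the right.

Let $\chi=1-2\max(\psi,0)$, evaluated at $q_x$. Thus $\chi=1$ for $q_x^1\le0$ and $\chi=0$ for $q_x^1\ge\alpha$. We treat two cases together:
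\begin{itemize}
\item[(a)] $f$ is a local function of the infinite chain, and $x$ is any site;
\item[(b)] $f$ is a function of the open chain, $x=N$, and $\CE_Nf=f$.
\end{itemize}
Define
\[
\bar f=\frac{\CE_{x-1}[(1-\chi)f]}{\CE_{x-1}[1-\chi]},\qquad C_xf=\chi\,\CE_xf+(1-\chi)\bar f .
\]
In case (b), $C_Nf$ does not depend on ball $N$ when $q_N^1\ge\alpha$. So it is defined for all $q_N\in Q$, and we regard it as a function on the chain continued to infinity on the right. By \eqref{ends},
\begin{equation}\label{mass}
m:=\int_Q(1-\chi)a_+\,dq=\int_{Q_N}(1-\chi)\,dq .
\end{equation}
Finally, put
\[
\eta=(v_x\cdot\nabla\chi)(\CE_xf-\bar f),\qquad
\Gamma_xf=\eta-\frac{1-\chi}m\int\eta\;dq_x\,\mathsf M(dv_x).
\]

\begin{lemma}\label{lem:cut}
The operator $C_x$ is a contraction in every $L^p$, commutes with $R$ and $S$, and satisfies $\CE_{x-1}C_x=\CE_{x-1}$. If $f$ is admissible, then so is $C_xf$, and
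\begin{equation}\label{comm}
AC_xf=C_xAf+\Gamma_xf .
\end{equation}
Moreover $\CE_{x-1}\Gamma_xf=0$. If $f$ is even, then $\Gamma_xf$ is odd and
\begin{equation}\label{gamma}
\|\Gamma_xf\|_{-1}\le C\big\|\mathbf 1_{\{q_x^1>0\}}(\CE_xf-\bar f)\big\|+C\|f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The identity $\CE_{x-1}C_x=\CE_{x-1}$ is immediate in case (a). In case (b) it follows from \eqref{mass} and from $a_+=1$ on the support of $\chi$. Jensen's inequality then shows that $C_x$ is a contraction. It commutes with $R$ and with the scattering of each ball, because $\chi$ depends only on $q_x$.

On the support of $\chi$, ball $x$ cannot touch ball $x+1$. So $\chi f$ is absolutely continuous along the product of the flows of the two chains $\{y\le x\}$ and $\{y>x\}$. Integrate over the second chain, whose equilibrium measure is invariant under its own flow. This shows that $\chi\CE_xf$ is absolutely continuous along the flow of the first chain, with
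\[
A(\chi\CE_xf)=\chi\CE_xAf+(v_x\cdot\nabla\chi)\CE_xf .
\]
This function vanishes when ball $x$ can touch ball $x+1$, so it is admissible.

On the support of $1-\chi$, ball $x$ cannot touch ball $x-1$. Apply the same argument to $(1-\chi)f$ and the chains $\{y<x\}$ and $\{y\ge x\}$. It shows that $\bar f$ is absolutely continuous along the flow of the first chain, with
\[
A\bar f=\overline{Af}-\frac1m\int(v_x\cdot\nabla\chi)\,\CE_xf\;dq_x\,\mathsf M(dv_x).
\]
The function $(1-\chi)\bar f$ vanishes at collisions of $x-1$ with $x$, and is unchanged by collisions of $x$ with $x+1$. So it is admissible. In the last integral we may replace $\CE_xf$ by $\CE_xf-\bar f$, since $v_x$ is centred. Adding the two formulas gives \eqref{comm}.

The function $\eta$ is supported in $\{0\le q_x^1\le\alpha\}$, where $a_+=1$ and $\mathsf t(q_{x-1},q_x)=1$. By \eqref{mass}, $\CE_{x-1}\Gamma_xf=0$.

Let $f$ be even, so that $\Gamma_xf$ is odd. Since $-S\ge\gamma(s_x)(1-\Pi_x)$ and these operators commute,
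\[
\|(1-\Pi_x)\Gamma_xf\|_{-1}=\|(1-\Pi_x)\eta\|_{-1}\le\|\gamma(s_x)^{-1/2}\eta\| .
\]
By \eqref{rate}, this is bounded by the first term in \eqref{gamma}. The remaining part $\Pi_x\Gamma_xf$ is odd, so its norm $\|\cdot\|_{-1}$ is at most $C\|\Pi_x\eta\|$. As $\Pi_xv_x=0$, we have
\[
\Pi_x\eta=\Pi_x\big[(v_x\cdot\nabla\chi)(1-\Pi_x)\CE_xf\big].
\]
By \eqref{rate} again, $\|\Pi_x\eta\|\le C\|s_x(1-\Pi_x)f\|\le C\|f\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Let $C^R=C_N$ and $\Gamma^R=\Gamma_N$ be the operators of case (b). Let $C^L$ and $\Gamma^L$ be their mirror images at ball $0$. The left and right operators act on different balls, so they commute. Put $\hat f=C^LC^Rf$.

All of (i), except $\hat J=J$, follows from Lemma~\ref{lem:cut}. The current $j_N$ is supported where $\chi=1$ and has zero mean in $v_N$, so $C^Rj_N=j_N$. The same holds on the left, and the other currents do not involve the end balls.

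Apply $C^LC^R$ to the first equation in \eqref{odd}, and use \eqref{comm} twice. This gives the identity in (ii), with
\[
e_R=C^L\big(\Gamma^Rz^+-C^RB_Rz^-\big),\qquad e_L=C^R\big(\Gamma^Lz^+-C^LB_Lz^-\big).
\]
Both terms of $e_R$ have zero conditional mean given the balls $x<N$, by Lemma~\ref{lem:cut} and the definition of $B_R$. The second term is odd, and its $L^2$ norm is at most $\|B_Rz^-\|\le\D(z)^{1/2}$. For the first term, observe that on $U_R$ we have $f-\bar f=\overline{B_Rf}-B_Rf$. So \eqref{gamma} gives
\[
\|\Gamma^Rz^+\|_{-1}\le C\|B_Rz^+\|+C\|z^+\|_1\le C\D(z)^{1/2}.
\]
The term $e_L$ is treated in the same way.
\end{proof}

\section{Energy transfer between neighbours}\label{sec4}

We begin with a geometric consequence of \eqref{geom}. Suppose that balls $y$ and $y+1$ touch, so that $n=\e+q_{y+1}-q_y$ has length $\sigma$. Then
\begin{align*}
2n\cdot q_y&=|\e+q_{y+1}|^2-\sigma^2-|q_y|^2\ge1-2r-\sigma^2>0,\\
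-2n\cdot q_{y+1}&=|\e-q_y|^2-\sigma^2-|q_{y+1}|^2\ge1-2r-\sigma^2>0 .
\end{align*}
So moving either ball towards a point near the centre of its cell separates the two. It follows that:
\begin{itemize}
\item[($\star$)] the set of allowed positions of any finite group of balls, the others being fixed or absent, is star-shaped with respect to every point of a neighbourhood of the origin.
\end{itemize}
This remains true if cells are cut by half-spaces containing a neighbourhood of the origin.

We use Bogovski\u{\i}'s theorem \cite[Lemma III.3.1]{Ga}. It states that on a bounded domain $\M$ which is star-shaped with respect to a ball, every $\rho\in L^2(\M)$ with zero integral is the divergence of a vector field in $H_0^1(\M)$. Such fields are a standard source of test functions in kinetic theory, see for instance \cite{DHHM}.

\begin{lemma}\label{lem:flow}
For $0\le x<N$ there is an odd function $h_x$ in the $L^2$ domain of $A$, depending only on the balls $x-1,\dots,x+2$, such that
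\[
\Pi Ah_x=E_x-E_{x+1},\qquad \|h_x\|_1+\|Ah_x\|\le C .
\]
There is also an odd function $h_*$ of the balls $0$ and $1$, with the same bounds, such that
\[
\Pi Ah_*=\bar E_0-k(q_1)\mathbf 1_{U_L}(q_0)\bar E_0
\]
for a bounded function $k$.
\end{lemma}

\begin{proof}
Relabel the balls so that $x=0$. If ball $-1$ or ball $2$ does not exist, omit the corresponding factor below. Expanding
\[
1=\big(\chi(q_{-1})+(1-\chi(q_{-1}))\big)\big(\chi(-q_2)+(1-\chi(-q_2))\big)
\]
gives four terms of the form $\omega\rho$. Here $\omega$ collects the factors $\chi$, and $\rho$ collects the factors $1-\chi$.

Fix one term. Let $I$ consist of $0$, $1$ and the balls that appear in $\rho$. Let $\M$ be the set of allowed positions of the balls in $I$, subject to $q_{-1}^1>-\alpha$ if $-1\in I$, and to $q_2^1<\alpha$ if $2\in I$. When $q_I\in\M$ and $\omega\ne0$, no ball of $I$ can touch a ball outside $I$. By ($\star$), Bogovski\u{\i}'s theorem applies to $\M$.

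By \eqref{geom}, there is a configuration in which balls $0$ and $1$ touch away from the walls, while the other balls of $I$ are at their centres. Let $b(q_I)\in\R^d$ be smooth and supported near this configuration. On the contact surface, the normal to $\M$ has opposite components in $q_0$ and in $q_1$. By the divergence theorem, we can therefore choose $b$ with
\[
\int_\M\dv_{q_0}b=\int_\M\rho=-\int_\M\dv_{q_1}b .
\]
Choose fields $c=(c_y)_{y\in I}$ and $c'=(c'_y)_{y\in I}$ in $H_0^1(\M)$ such that
\[
\dv c=\rho-\dv_{q_0}b,\qquad \dv c'=-\rho-\dv_{q_1}b .
\]
Extend them by zero, and set
\[
h=\frac d2\,\omega\Big((v_0+v_1)\cdot b+\sum_{y\in I}\frac{v_y}{s_y^2}\cdot\big(s_0^2c_y+s_1^2c'_y\big)\Big).
\]
The first term is continuous at collisions, because a collision of balls $0$ and $1$ conserves $v_0+v_1$. The second term is a limit, in the graph norm of $A$, of functions that vanish whenever a ball of $I$ collides. The only singular factors in $h$ and $Ah$ are the $1/s_y$. These are square integrable because $d\ge3$. So $h$ is in the domain of $A$, and $\|h\|_1+\|Ah\|\le C$.

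Since $\Pi(v_y\otimes v_{y'})=\delta_{yy'}(s_y^2/d)\,\mathrm{Id}$, we find
\[
\Pi Ah=\tfrac12\omega\big(s_0^2(\dv_{q_0}b+\dv c)+s_1^2(\dv_{q_1}b+\dv c')\big)=\omega\rho\,(E_0-E_1).
\]
Summing the four terms gives $h_x$.

For $h_*$, return to the original labels and write $1=\chi(-q_1)+(1-\chi(-q_1))$. This gives two terms $\omega\rho$, with $I=\{0\}$ and $I=\{0,1\}$ respectively. For each of them, solve $\dv c=\rho-k_0\,\rho\mathbf 1_{U_L}(q_0)$ in $H_0^1(\M)$, where the constant $k_0$ makes the integral vanish. Let $h_*$ be the sum of the two functions $d\,\omega\bar E_0\sum_{y\in I}v_y\cdot c_y/s_y^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bond}]
Let $h=h_x+\dots+h_{y-1}$. Then $\D(h)\le C(y-x)$. Also $\|(1-\Pi)Ah\|^2\le C(y-x)$, because terms with disjoint supports are orthogonal. By the antisymmetry of $A$,
\[
\la E_x-E_y,G\ra=-\la h,AG\ra-\la(1-\Pi)Ah,G\ra .
\]
The first term is at most $\D(h)^{1/2}|AG|_0$ in absolute value. The second is at most $\gamma_0^{-1/2}\|(1-\Pi)Ah\|\,\|G\|_1$. This proves \eqref{bond1}.

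The function $k(q_1)\mathbf 1_{U_L}(q_0)\bar E_0$ lies in the range of the projection $-B_L$. So the same argument with $h_*$ gives $\la\bar E_0,G\ra^2\le C\E_0(G)$. Together with \eqref{bond1}, this proves \eqref{bond2}.
\end{proof}

\section{The heat equation}\label{sec5}

The following lemma says that energy is the only conserved quantity. It is proved in the Appendix.

\begin{lemma}\label{lem:erg}
Let $m\in\mathbb M$ satisfy $\Pi m=m$, and suppose that $\la m,[Ah]\ra=0$ for every odd admissible local function $h$. Then $m$ is a multiple of $\bar E_0$.
\end{lemma}

Fix $f\in C[0,1]$. Put $\lambda=N^{-2}$ and $F=\lambda(\lambda-L)^{-1}Y_N(f)$. By \eqref{odd},
\begin{equation}\label{energy}
\|F\|^2+N^2\D(F)=\la Y_N(f),F\ra\le C .
\end{equation}
Let $\vartheta_N$ equal $\frac2d\sqrt N\la\bar E_x,F\ra$ on $[x/N,(x+1)/N)$ for $0\le x\le N$, and zero elsewhere. Bessel's inequality gives $\frac d2\int\vartheta_N^2\le\|F\|^2$.

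\begin{proposition}\label{prop:liminf}
Suppose that $\vartheta_N\to\vartheta$ weakly in $L^2(\R)$ along a subsequence. Then $\vartheta\in H_0^1(0,1)$ and, along this subsequence,
\[
\kappa\int\vartheta'^2\le\liminf N^2\D(F).
\]
\end{proposition}

\begin{proof}
We may assume that $N^2\D(F)$ converges, and we pass to further subsequences freely. By Proposition~\ref{prop:glue}, the local function $\hat F^+$ of the infinite chain satisfies
\[
A\hat F^+=(\lambda-S)\hat F^-+e,\qquad e=e_L+e_R,\qquad \|e\|_{-1}\le C/N .
\]

\emph{Step 1: localization.} For a finitely supported sequence $b=(b_x)$, let $b_x'=b_x-b_{x+1}$, let $|b|$ be its $\ell^2$ norm, and put $\Psi_b=\sum_xb_x'C_x$. Summation by parts gives, for local $\phi$,
\begin{equation}\label{Psi}
[\Psi_b\phi]=\sum_xb_x\,\tau_{-x}\Delta_x\phi+\sum_xb_x'\,\tau_{-x}(C_x-1)\Delta_x\phi .
\end{equation}
Hence $\|[\Psi_b\phi]\|\le(|b|+2|b'|)\|\phi\|$, and the same bound holds for the norms $\|\cdot\|_{\pm1}$. The function $\Psi_b\hat F^+$ is local, even and admissible. Since $\Gamma_x=\Gamma_x\Delta_x$, formula \eqref{comm} gives
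\begin{equation}\label{APsi}
[A\Psi_b\hat F^+]=[\Psi_b(\lambda-S)\hat F^-]+[\Psi_be]+\Gamma_0m_b,\qquad
m_b=\sum_xb_x'\,\tau_{-x}\Delta_x\hat F^+ .
\end{equation}
By \eqref{gamma}, $\|\Gamma_0m\|_{-1}\le C(\|m\|+\|m\|_1)$ for even $m\in\mathbb M$.

Fix $\beta\in C_c^\infty(\R)$ and take $b_x=\sqrt N\beta(x/N)$. Then
\[
|b|=N(\|\beta\|_{L^2}+o(1)),\qquad |b'|=O(1),\qquad |b''|=O(1/N).
\]

\emph{Step 2: the last term in \eqref{APsi}.} By \eqref{energy}, $\|m_b\|\le C$ and $\|m_b\|_1\le C/N$. So we may assume that $m_b$ converges weakly to some $m\in\mathbb M$ with $\Pi m=m$. Apply \eqref{Psi} and \eqref{APsi} with $b'$ in place of $b$. They show that $g'=\Psi_{b'}\hat F^+$ satisfies
\[
\|[g']-m_b\|\le C/N,\qquad \|[Ag']\|_{-1}\le C/N .
\]
For every odd admissible local $h$, it follows that
\[
\la m,[Ah]\ra=\lim\lla g',Ah\rra=-\lim\lla Ag',h\rra=0 .
\]
By Lemma~\ref{lem:erg}, $m=t\bar E_0$, where
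\[
t=\lim\frac2d\sum_xb_x'\la\hat F^+,\bar E_x\ra=-\int\beta'\vartheta .
\]
Here we used Proposition~\ref{prop:glue}(i); the sites $0$ and $N$ contribute only $O(N^{-1/2})$. Therefore $\Gamma_0m_b\to t\,\Gamma_0\bar E_0$ weakly for the norm $\|\cdot\|_{-1}$.

To identify this limit, put $g_0=(\psi+\chi-\frac12)E_0-\frac d2\chi$, with $\psi$ and $\chi$ evaluated at $q_0$. This function is even and satisfies $Sg_0=0$. It is admissible because $\psi+\chi-\frac12$ vanishes for $|q_0^1|\ge\alpha$. A direct computation gives
\[
\Gamma_0\bar E_0=(v_0\cdot\nabla\chi)\bar E_0=Ag_0-j .
\]

\emph{Step 3: the boundary term.} The term $[\Psi_be]$ is bounded in $\|\cdot\|_{-1}$. Let $k\in\mathbb M$ be odd and local with $\|k\|_1<\infty$. Such $k$ are dense in the dual space. By \eqref{Psi},
\[
\la[\Psi_be],k\ra=\sum_xb_x\la e,\tau_xk\ra+O(1/N).
\]
By Proposition~\ref{prop:glue}(ii), and since $k$ is odd, $\la e,\tau_xk\ra$ vanishes unless the support of $\tau_xk$ contains $0$ or $N$. So the sum is $O(N^{-1/2})$, and $[\Psi_be]\to0$ weakly.

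\emph{Step 4: conclusion.} Consider the Hilbert space of pairs $(p,p')$ of elements of $\mathbb M$, with $p'$ odd, completed under $\|p\|_1^2+\|p'\|_{-1}^2$. Let $\mathcal K$ be the closure of the set of pairs $([g],[Ag])$, with $g$ even, local and admissible. By \eqref{kappa}, the squared distance from $(0,j)$ to $\mathcal K$ is $\kappa$.

By Step 1, the pairs
\[
X_N=\big([\Psi_b\hat F^+],[\Psi_b(\lambda-S)\hat F^-]\big)
\]
have squared norm at most $(\|\beta\|_{L^2}^2+o(1))N^2\D(F)$. Let $X$ be a weak limit. The subspace $\mathcal K$ is weakly closed, so \eqref{APsi} and Steps 2 and 3 give $X-t(0,j)\in\mathcal K$. Consequently
\[
\kappa\Big(\int\beta'\vartheta\Big)^2=\kappa t^2\le\|X\|^2\le\|\beta\|_{L^2}^2\lim N^2\D(F).
\]
This holds for all $\beta\in C_c^\infty(\R)$, and $\kappa>0$. So $\vartheta\in H^1(\R)$, with the claimed bound. Since $\vartheta$ vanishes outside $[0,1]$, it belongs to $H_0^1(0,1)$.
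\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By linearity, density and the maximum principle, it suffices to treat $\varphi(\xi)=\sin(\pi\ell\xi)$ with $\ell\in\mathbb N$. Then $\varphi_t=e^{-\nu t}\varphi$, where $\nu=2\kappa\pi^2\ell^2/d$. Take $f=(1+\nu)\varphi$ above.

By \eqref{energy}, $\la Y_N(f),F\ra=2\la Y_N(f),F\ra-\|F\|^2-N^2\D(F)$. So Proposition~\ref{prop:liminf} gives
\[
\limsup\la Y_N(f),F\ra\le\sup_{\vartheta\in H_0^1}\int\Big(d\,f\vartheta-\frac d2\vartheta^2-\kappa\vartheta'^2\Big)=\int\Big(\frac d2\varphi^2+\kappa\varphi'^2\Big)=:M .
\]
Let $G$ be $N^{-1/2}G(\varphi,g)$ minus its mean. Then $\|G-Y_N(\varphi)\|\to0$, and so $\la Y_N(f),G\ra\to\frac d2\int f\varphi=M$. By Lemma~\ref{lem:test},
\[
\limsup N^2\E_\lambda(G)\le\int\Big(\frac d2\varphi^2+\Q(g)\varphi'^2\Big).
\]
Identity \eqref{dir}, multiplied by $N^2$, now yields
\[
\|G-F^+\|^2\le N^2\E_\lambda(G)-2\la Y_N(f),G\ra+\la Y_N(f),F\ra\le(\Q(g)-\kappa)\int\varphi'^2+o(1).
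\]
Also $\|F^-\|^2\le\D(F)/\gamma_0\to0$. Letting $\Q(g)\downarrow\kappa$, we conclude that $\|F-Y_N(\varphi)\|\to0$. Hence
\[
N^2LF+\nu F=(1+\nu)(F-Y_N(\varphi))\to0 .
\]
Duhamel's formula gives $\|P_{N^2t}F-e^{-\nu t}F\|\le t\,\|N^2LF+\nu F\|$, and the theorem follows.
\end{proof}

\appendix
\section{Conserved quantities}

We prove Lemma~\ref{lem:erg}. The argument is in the spirit of \cite{FFL}. Put $\ell(f)=\la m,[f]\ra$. This functional is translation invariant and satisfies $\ell(f)=\ell(\Pi f)$. Thus $\ell(Ah)=0$ for all admissible local $h$, even or odd. If $f$ depends on the balls in an interval $I$, exponential mixing gives
\begin{equation}\label{ell}
|\ell(f)|\le\|m\|\sum_x\|\Delta_xf\|\le C|I|^{1/2}\|f\| .
\end{equation}

\emph{Step 1: positions.} Let $I=[-n,n]$. Consider functions of the speeds $s_I$ and of the positions $q_{-n-1},\dots,q_{n+1}$. By \eqref{ell}, on this space $\ell=\la F,\cdot\ra$ for some $F$ in the space.

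Take $h=k(s_I)\,v_y\cdot c(q)$ with $y\in I$. Here $k$ and $c$ are smooth and compactly supported, $c$ in the open set of allowed positions. Then $h$ is admissible and $\Pi Ah=k\,s_y^2\dv_{q_y}c/d$. The density of $\mu$ is locally constant in $q_y$. So $\ell(Ah)=0$ means that $\nabla_{q_y}F=0$.

By ($\star$), the allowed values of $q_I$ form a connected set when $q_{\pm(n+1)}$ are fixed. Hence $F$ does not depend on $q_I$. For a fixed local $f$ and all large $n$, this gives
\[
\ell(f)=\ell\big(\mu(f\mid s_I,q_{-n-1},q_{n+1})\big).
\]
As $n\to\infty$, this conditional expectation converges exponentially fast in $L^2$ to $\mu(f\mid s)$, the conditional expectation given all speeds. By \eqref{ell}, $\ell(f)=\ell(\mu(f\mid s))$.

\emph{Step 2: collisions.} Let $F_I(s_I)$ represent $\ell$ on the functions of $s_I$. By Step 1, $\ell(f)=\la F_I,f\ra$ for every function $f$ of the balls in $I$.

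Let $y,y+1\in I$. Let $\zeta(q_I)$ be smooth and supported near a configuration in which these two balls touch away from the walls, while the other balls of $I$ are at their centres. Let $n(q)$ be the unit vector joining the two centres, and let $\iota_q$ exchange the components of $v_y$ and $v_{y+1}$ along $n(q)$. For smooth compactly supported $k$, the function
\[
h=\zeta(q_I)\big(k(v_I)+k(\iota_qv_I)\big)
\]
is admissible. By the divergence theorem, $\la F_I,Ah\ra=0$ becomes
\[
\int_{\text{contact}}\zeta\int\big(F_I-F_I\circ\iota_q\big)\,(v_y-v_{y+1})\cdot n(q)\;k\;d\mathsf M^{\otimes I}=0 .
\]
So $F_I=F_I\circ\iota_q$ almost everywhere. Given the speeds, and with uniformly distributed directions, the new energy of ball $y$ has a positive density on $(0,E_y+E_{y+1})$. Therefore $F_I$ depends on $(s_y,s_{y+1})$ only through $E_y+E_{y+1}$. In particular, $F_I$ is a symmetric function of $s_I$.

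\emph{Step 3: linearity.} The speeds are independent and identically distributed, and $\mu(F_{I'}\mid s_I)=F_I$ for $I\subset I'$. So the component of order $p$ in the Hoeffding decomposition of $F_I$ is a sum of $\binom{|I|}p$ orthogonal copies of one function, which does not depend on $I$. By \eqref{ell}, $\|F_I\|^2\le C|I|$. Hence the components of order $p\ge2$ vanish, and $F_I=\sum_{x\in I}\phi(E_x)$.

By Step 2, $\phi(E)+\phi(E')$ is a function of $E+E'$, so $\phi$ is affine. Thus there is a constant $t$ with $\la m-t\bar E_0,[f]\ra=0$ for all local $f$. The elements $[f]$ are dense in $\mathbb M$, so $m=t\bar E_0$. \qed

\begin{thebibliography}{99}

\bibitem{BHLLO} C. Bernardin, F. Huveneers, J. L. Lebowitz, C. Liverani and S. Olla, Green--Kubo formula for weakly coupled systems with noise, \emph{Comm. Math. Phys.} 334 (2015), 1377--1412.

\bibitem{BO} C. Bernardin and S. Olla, Transport properties of a chain of anharmonic oscillators with random flip of velocities, \emph{J. Stat. Phys.} 145 (2011), 1224--1255.

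\bibitem{BLR} F. Bonetto, J. L. Lebowitz and L. Rey-Bellet, Fourier's law: a challenge to theorists, in \emph{Mathematical Physics 2000}, Imperial College Press, 2000, 128--150.

\bibitem{BLPS} L. Bunimovich, C. Liverani, A. Pellegrinotti and Yu. Suhov, Ergodic systems of $n$ balls in a billiard table, \emph{Comm. Math. Phys.} 146 (1992), 357--396.

\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, Heat equation from a deterministic dynamics, \emph{Invent. Math.} (2026).

\bibitem{CPT} E. A. Carlen, G. Posta and I. P. T\'oth, Spectral gap for the stochastic exchange model, arXiv:2504.13533.

\bibitem{CG} A. V. Cherkaev and L. V. Gibiansky, Variational principles for complex conductivity, viscoelasticity, and similar problems in media with complex moduli, \emph{J. Math. Phys.} 35 (1994), 127--145.

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.

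\bibitem{DHHM} H. Dietert, F. H\'erau, H. Hutridurga and C. Mouhot, Quantitative geometric control in linear kinetic theory, preprint, 2022.

\bibitem{DL} D. Dolgopyat and C. Liverani, Energy transfer in a fast-slow Hamiltonian system, \emph{Comm. Math. Phys.} 308 (2011), 201--225.

\bibitem{FFL} J. Fritz, T. Funaki and J. L. Lebowitz, Stationary states of random Hamiltonian systems, \emph{Probab. Theory Related Fields} 99 (1994), 211--236.

\bibitem{FGW} T. Funaki, C. Gu and H. Wang, Quantitative homogenization and hydrodynamic limit of nongradient exclusion process, \emph{Comm. Pure Appl. Math.} 79 (2026), 1562--1672.

\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{GG08} P. Gaspard and T. Gilbert, On the derivation of Fourier's law in stochastic energy exchange systems, \emph{J. Stat. Mech.} (2008), P11021.

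\bibitem{GG09} P. Gaspard and T. Gilbert, Heat transport in stochastic energy exchange models of locally confined hard spheres, \emph{J. Stat. Mech.} (2009), P08020.

\bibitem{GL} A. Gaudilli\`ere and C. Landim, A Dirichlet principle for non reversible Markov chains and some recurrence theorems, \emph{Probab. Theory Related Fields} 158 (2014), 55--89.

\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat, Quantitative homogenization of interacting particle systems, \emph{Ann. Probab.} 50 (2022), 1885--1946.

\bibitem{Go} M. I. Gordin, The central limit theorem for stationary processes, \emph{Dokl. Akad. Nauk SSSR} 188 (1969), 739--741.

\bibitem{GKS} A. Grigo, K. Khanin and D. Sz\'asz, Mixing rates of particle systems with energy exchange, \emph{Nonlinearity} 25 (2012), 2349--2376.

\bibitem{KOS} T. Komorowski, S. Olla and M. Simon, The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators, arXiv:2609.11229.

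\bibitem{LO} C. Liverani and S. Olla, Toward the Fourier law for a weakly interacting anharmonic crystal, \emph{J. Amer. Math. Soc.} 25 (2012), 555--583.

\bibitem{O} S. Olla, Role of conserved quantities in Fourier's law for diffusive mechanical systems, \emph{C. R. Physique} 20 (2019), 429--441.

\bibitem{OS} S. Olla and M. Sasada, Macroscopic energy diffusion for a chain of anharmonic oscillators, \emph{Probab. Theory Related Fields} 157 (2013), 721--775.

\bibitem{S} M. Sasada, Spectral gap for stochastic energy exchange model with nonuniformly positive rate function, \emph{Ann. Probab.} 43 (2015), 1663--1711.

\bibitem{V} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals}, Longman, 1993, 75--128.

\end{thebibliography}

\end{document}
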